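\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{rmk}{Remark}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\la}{\label}
\newcommand{\fr}{\frac}
\newcommand{\Rr}{{\mathbb R}}
\newcommand{\II}{{\mathbb I}}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\St}{{\mathcal S}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\mm}{{\mathsf m}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Blow up for Oldroyd-B]{Blow Up of Smooth Solutions of the Forced Oldroyd-B System Coupled to Stokes Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that smooth solutions of the three dimensional Oldroyd-B system coupled to Stokes flow can blow up in finite time. The initial polymer density is nonnegative, smooth and compactly supported, and the initial stress is in equilibrium. The fluid is stirred by a compactly supported body force which is $C^\infty$ in space and time, through the time of blow up. The stress equation is not forced, and the Deborah number is arbitrary. The stress stays nonnegative and bounded in $L^1$, and its $L^p$ norm diverges for every $p>1$. The singularity is made of an infinite sequence of thin straight filaments under tension, each of which draws out the next.
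\end{abstract}

\maketitle

\section{Introduction}

A dilute polymer solution is a viscous liquid that carries many long flexible molecules. In the simplest kinetic description each molecule is a Hookean spring with end-to-end vector $m$, and the state of the suspension is a distribution $f(x,m,t)$ which solves a Fokker-Planck equation. The flow stretches the springs, and the springs pull back on the solvent. Because the springs are linear, the density $\rho=\int f\,dm$ and the added stress $\sigma=\int m\otimes m\,f\,dm$ obey closed equations,
\be
D_t\rho=0,\qquad D_t\sigma=(\na u)\sigma+\sigma(\na u)^T-\beta(\sigma-\rho\II),
\la{ob}
\ee
where $D_t=\pa_t+u\cdot\na$. When inertia is neglected, the velocity solves
\be
-\Delta u+\na p=k\dv\sigma+F,\qquad \dv u=0.
\la{stokes}
\ee
This is the Oldroyd-B model \cite{old} in the form studied by Constantin and Sun \cite{cs}, with a body force $F$. The constant $\beta\ge0$ is the relaxation rate and $k>0$ is the strength of the coupling. The solutions that come from a kinetic distribution have $\rho\ge0$ and $\sigma\ge0$. For them the energy balance controls $\sigma$ in $L^1$, while the continuation of a smooth solution requires control in $L^\infty$. The basic question is whether the elasticity of the fluid can produce a singularity in finite time.

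Local existence and global existence for small data are well understood (\cite{gs}, \cite{llz}, \cite{cs}), and so are continuation criteria (\cite{cm}, \cite{kmt}). For large data, global regularity is known in two dimensions when the stress is allowed to diffuse (\cite{ck}, \cite{wzz}). Without diffusion the two dimensional problem is mildly ill-posed in $L^\infty$ \cite{em}, and computations with a smooth body force show the growth of thin strands of large stress \cite{ts}. Constantin and Sun left the large data problem open. They discussed a one dimensional model that blows up, and pointed out that it misses incompressibility and the dissipation that comes with the sign of $\sigma$. We refer to \cite{rt} for a survey and to \cite{wzz} for a recent account. To our knowledge, no finite time singularity from smooth, localized data has been known for (\ref{ob}, \ref{stokes}), with or without a smooth force.

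In this paper we construct such a singularity in $\Rr^3$. For all $k>0$, $\beta\ge0$ and $T>0$ we find $0\le\rho_0\in C_0^\infty(\Rr^3)$ and $F\in C_0^\infty(\Rr^3\times\Rr)$ such that the solution with $\sigma_0=\rho_0\II$ is smooth for $t<T$ and
$$
\lim_{t\to T}\|\sigma(\cdot,t)\|_{L^p}=\infty\quad\mbox{for every }1<p\le\infty .
$$
This is Theorem \ref{main}. In particular, the $L^1$ bound cannot be improved in the scale of Lebesgue spaces. The proof uses the force, and it uses the fact that the density may vanish. We do not settle the unforced problem, or the case $\rho\equiv1$, $\beta>0$.

The plan of adding infinitely many finer and finer pieces, with errors so small that their sum is an admissible force, is due to C\'ordoba and Mart\'{\i}nez-Zoroa (\cite{cmz1}, \cite{cmz2}). Forces that are smooth in both space and time were obtained in this way in (\cite{abc}, \cite{ab}). Blow up with a smooth force has also been obtained for the Navier-Stokes equations (\cite{oai}, \cite{lr}). That singularity is inertial. Here the equation of the solvent is linear and elliptic, and the singularity has to come from the polymers. In (\cite{cmz2}, \cite{abc}, \cite{ab}) each piece amplifies a finer oscillation. A positive stress damps short waves of displacement, and we use a different mechanism, which we now describe.

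A flow that stretches a straight segment by a huge factor turns a very small, smooth amount of polymer into a filament. The tension of the filament is small, but its stress is huge because its cross section is tiny. This is the birefringent strand of the rheological literature \cite{hrc}, and it acts on the fluid as a slender body does \cite{bat}. The gradient of its tension drives a jet along the axis, with very large shear. The filament also resists bending. Therefore a cross flow that is tiny in any prescribed $C^N$ norm can move the nearby fluid across the jet. We give the filament five strands, so that the profile of the jet at the center is $\re y^5$, and we use a travelling cross flow to wag a short segment of polymer-free fluid in this jet. The segment stays straight and is stretched by a much larger factor than the first one, in a much shorter time. It draws out the next filament, and the process repeats.

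In the second section we describe the stretched segments and the motion that produces them. In the third section we prove the estimates for the Stokes system. The main one concerns five tense strands in an oscillating cross flow, and is uniform in their stiffness. In the fourth section we pass from a stretched segment to a filament. In the fifth section we construct the travelling wave on the filament. In the sixth section we close the induction and prove the theorem.

\section{Transport of the stress: kinematic observations}

By rescaling time and multiplying $(\rho,\sigma)$ by a constant we may take $k=1$ and $T=1$. We write $x=(x_1,x')$, and a prime always denotes the last two components. We identify the plane of these components with $\mathbb C$ when convenient. In expressions like $\sigma^{1j}$ and $\sigma^{ij}$ the indices $i,j$ are $2$ or $3$. We fix a smooth even cutoff $0\le\chi\le1$, equal to one on $[-\fr12,\fr12]$ and supported in $(-1,1)$.

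Let $L_u\sigma=u\cdot\na\sigma-(\na u)\sigma-\sigma(\na u)^T$ be the Lie derivative. For a diffeomorphism $\Phi$ we put $\Phi_*\sigma=(\na\Phi\,\sigma\,\na\Phi^T)\circ\Phi^{-1}$ and $\Phi^*=(\Phi^{-1})_*$. Let $X_{s,t}$ be the flow of $u$ from time $s$ to time $t$. For given $u$ the equations (\ref{ob}) are linear. If $\sigma_0=\rho_0\II$, then $\sigma=\rho\,{\mathsf C}$, where ${\mathsf C}(0)=\II$ and
\be
{\mathsf C}(t)=e^{-\beta(t-t_0)}(X_{t_0,t})_*{\mathsf C}(t_0)+\beta\int_{t_0}^te^{-\beta(t-s)}(X_{s,t})_*\II\,ds .
\la{conf}
\ee
If $\Phi$ preserves volume and $\pa_t\Phi+u\cdot\na\Phi=(u+v)\circ\Phi$, then
\be
(\pa_t+L_{u+v})\Phi_*\Sigma=\Phi_*(\pa_t+L_u)\Sigma,\qquad (\dv\Phi_*\Sigma)\circ\Phi=\dv(\Sigma\na\Phi).
\la{piola}
\ee
The second formula is Piola's identity; its right hand side is computed for each component of $\Phi$.

\subsection{Orders of magnitude}
One step of the construction depends on a fixed integer $N\ge1$ and on a small number $\e$. We set
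\be
\begin{gathered}
\LL=\log\fr1\e,\qquad \Lambda=e^{\LL^{3/4}},\qquad M=\LL^2,\qquad \e_+=e^{-M},\qquad\Lambda_+=e^{\LL^{3/2}},\\
A=20(N+10),\qquad \de=\e^{1/A^2},\qquad \eta=\de^A .
\end{gathered}
\la{param}
\ee
Thus $\e_+,\Lambda_+$ are the values of $\e,\Lambda$ at the next step. As $\e\to0$, every power of $\Lambda$ is small compared to $1/\de$, and every power of $1/\e$ is small compared to $\Lambda_+$.

We write $a\lesssim b$ if $a\le\Lambda^Cb$ for $\e\le\e_0$, and $a\approx b$ if also $b\lesssim a$. Given a list of admissible derivatives, we write $\varphi=\OO(b)$ if $|\pa^\alpha\varphi|\lesssim b$ for every $\alpha$. The constants $C,\e_0$ may depend on $\alpha$, $N$ and $\beta$, but not on the configuration defined below. The symbol $O$ has its usual meaning. Borrowing Colombeau's terms, we call a function \emph{moderate} if each of its derivatives in $(x,t)$ is $\lesssim\e^{-j}$ for some $j$, and \emph{negligible} if each is $\lesssim\e^j$ for all $j$.

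We solve equations up to negligible errors by the following \emph{iteration principle}. Suppose that a map $\mathcal M$ satisfies $\mathcal M(0)=\OO(1)$ and that, for some $c>0$ and all $j\ge0$,
\be
\Xi,\Xi'=\OO(1),\quad \Xi-\Xi'=\OO(\de^j)\quad\Longrightarrow\quad\mathcal M\Xi-\mathcal M\Xi'=\OO(\de^{j+c}).
\la{iter}
\ee
Then there is $\Xi=\mathcal M(0)+\OO(\de^c)$ such that $\mathcal M\Xi-\Xi$ is negligible. Indeed, the iterates $\Xi_j=\mathcal M^j(0)$ satisfy $\Xi_{j+1}-\Xi_j=\OO(\de^{cj})$. Let $j_\e\le\LL$ be the largest integer such that, for $1\le j\le j_\e$, the derivatives of order at most $j_\e$ of this difference are bounded by $\de^{cj/2}$. Then $j_\e\to\infty$ as $\e\to0$, and we take $\Xi=\Xi_{j_\e}$. Note that at most $\LL$ iterations are used.

\subsection{Stretched segments}
Consider a smooth, compactly supported solution $(u,p,\rho,\sigma,F)$ of (\ref{ob}, \ref{stokes}) on $\Rr^3\times[0,1]$, with $\sigma_0=\rho_0\II\ge0$. Suppose that for $t_0\le t\le1$ a material segment $J(t)$ lies on the $x_1$ axis of a frame that moves by rigid motions $\mathcal R(t)$. In this frame we put
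$$
b=u_1(x_1,0,t),\qquad B=\na'u'(x_1,0,t),\qquad D_0=\pa_t+b\pa_1 .
$$
The stretch $P$ and the transverse deformation $W_0$ are defined on $J(t)$ by
$$
D_0P=(\pa_1b)P,\qquad D_0W_0=BW_0,\qquad P(t_0)=1,\quad W_0(t_0)=\II .
$$
By incompressibility $\det W_0=1/P$. We denote by $a_c$ the midpoint of $J(t_0)$. We call this a \emph{configuration of level $\e$} if the following hold.

\smallskip
\noindent(H1) The derivatives $\pa^\alpha$ of $u$ (in the fixed frame) and of $\mathcal R$ obey the Gevrey bound $\Lambda^{1+|\alpha|}(\alpha!)^2$.

\noindent(H2) $|J(t_0)|\ge1/\Lambda$, $J(t)\subset[-3,3]$, and $\rho=0$ within distance $1/\Lambda$ of $J(t)$.

\noindent(H3) Along the trajectories in $J$, for $t_0\le s\le t\le1$,
$$
\fr{P(t)}{P(s)}\ge\fr1\Lambda,\qquad P\le\fr\Lambda\e,\qquad|W_0||W_0^{-1}|\le\Lambda,\qquad\int_{t_0}^1\sup_{J(t)}|\pa_1b|\,dt\le300\LL,
$$
and $P(1)\ge1/(\Lambda\e)$ on the trajectory of $a_c$.

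\noindent(H4) On the past trajectory of $a_c$ we have $|\na X_{s,t}|\le\Lambda$ for all $s,t\in[0,t_0]$.
\smallskip

Our aim is to pass from level $\e$ to level $\e_+$ with a small change of $\rho_0$ and $F$.

\subsection{A segment in a jet}
Consider a jet with axial velocity $\dot q=\re y^5$, where $y\in\mathbb C$ is the transverse variable. Suppose that a cross flow keeps a material line in the position $y=z(q,\omega\tau)$ at time $\tau$, where
\be
\begin{gathered}
z(q,\alpha)=\zeta(\alpha)\big(q+\gamma(21\alpha)\big),\\
\zeta(\alpha)=e^{i\alpha}+\tfrac15e^{-4i\alpha},\qquad\gamma(\alpha)=e^{i\alpha}-\tfrac1{10}e^{-i\alpha}+\tfrac7{200}e^{-3i\alpha}.
\end{gathered}
\la{z}
\ee
The line is straight at all times. Let brackets denote averages in $\alpha$. The frequencies of $\zeta^5$ and $\zeta\bar\zeta^4$ are at most $20$ in absolute value, those of $\zeta\bar\zeta^4$ are congruent to $2$ modulo $5$, and $\langle\zeta^5\rangle=1$. The odd moments of $\gamma$ vanish, $\langle\gamma^2\rangle=-\fr15$ and $\langle\gamma^4\rangle=\fr15$. Consequently
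\be
\langle z^5\rangle=q(1-q^2)^2=:b_*(q),\qquad\langle\zeta\bar z^4\rangle=0 .
\la{avg}
\ee
The source at $q=0$ stretches exponentially, while the double zeros at $q=\pm1$ compress only algebraically. The second identity keeps cross sections round.

\begin{prop}\la{wag}
Let $M$ be large and $\omega\ge M^4$. Assume that for $|q|\le2$, $0\le\tau\le M$, with $z,\zeta$ evaluated at $\alpha=\omega\tau$,
$$
b(q,\tau)=\re z^5+O(1/\omega),\qquad B(q,\tau){\mathsf n}=-5\zeta\re(z^4{\mathsf n})+O(|{\mathsf n}|/\omega),
$$
and that the first relation can be differentiated once in $q$. Then there is $|q_c|\le\fr14$ such that the trajectories of $\dot q=b$ that start in $|q-q_c|\le\fr12$ remain in $|q|<1$. Along them
$$
cM^{-2}\le P(\tau_2)/P(\tau_1)\le2e^M\quad(\tau_1\le\tau_2),\qquad|W_0||W_0^{-1}|\le2,\qquad|\pa_qb|\le299,
$$
and $P(M)\ge e^M/2$ on the trajectory of $q_c$.
\end{prop}

\noindent{\bf Proof.} We subtract from $q$ the periodic primitive of $\re z^5-b_*$, divided by $\omega$. This gives a variable $\hat q=q+O(1/\omega)$ with $\dot{\hat q}=b_*(\hat q)+O(1/\omega)$. An integration by parts gives
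$$
\log\fr{P(\tau_2)}{P(\tau_1)}=\int_{\tau_1}^{\tau_2}\pa_qb_*(\hat q)\,d\tau+O(M/\omega).
$$
The function $h=1-\hat q^2$ obeys $\dot h=-2\hat q^2h^2+O(1/\omega)$. If $|q(0)|\le\fr34$, then $1/h\le3+3\tau$ as long as $h\ge1/(4M)$, and hence for all $\tau\le M$. Therefore $|q|<1$ and
$$
1\ge\pa_qb_*(\hat q)=h^2-4\hat q^2h\ge2\dot h/h-O(M/\omega).
$$
This proves the bounds on $P(\tau_2)/P(\tau_1)$. The ends of the interval $|\hat q|\le\omega^{-1/2}$ are crossed outward, so by connectedness some trajectory never leaves it. On this trajectory $\pa_qb_*\ge1-6/\omega$, and its initial point is $q_c$. Next,
$$
B{\mathsf n}=-\tfrac52\zeta z^4\,{\mathsf n}-\tfrac52\zeta\bar z^4\,\bar{\mathsf n}+O(|{\mathsf n}|/\omega).
$$
By (\ref{avg}), the second term is removed by a linear change of ${\mathsf n}$ which is within $O(1/\omega)$ of the identity. The first term generates conformal maps, so $|W_0||W_0^{-1}|\le e^{CM/\omega}$. Finally, $5|\zeta||z|^4<260$ for $|q|\le1$.\qed

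\section{Coupling to the Stokes system}

\subsection{Slender sources}
We use a local version of the Stokes operator. Let $\ell=\de^7$ and
$$
\St H=\curl\curl(\mathcal H*H),\qquad\mathcal H(x)=-\fr{|x|}{8\pi}\chi(|x|/\ell).
$$
Then $\St H$ is divergence-free and, with $p=\dv\Delta\mathcal H*H$,
\be
-\Delta\St H+\na p=H+\mathcal E*H,\qquad\mathcal E(x)=\ell^{-3}\mathcal E_1(x/\ell),
\la{trunc}
\ee
where $\mathcal E_1\in C_0^\infty$ is fixed. Both $\St H$ and $p$ are supported within distance $\ell$ of the support of $H$. We write $G(y)=-\fr1{2\pi}\log|y|$. Convolution with $G$ is taken in the transverse variables.

\begin{prop}\la{slender}
Let $\e\le r\le\ell\le L\le1$, and let $L\pa_1$ and $r\na'$ be the admissible derivatives. Assume that for $|x_1-x_1^0|\le2\ell$ the force $H$ is supported in $|x'|\lesssim r$, with $H_1=\OO({\mathsf a}_1/r^2)$ and $H'=\OO({\mathsf a}_2/r^2)$. Then for $|x_1-x_1^0|\le\ell$, $|x'|\lesssim r$,
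$$
(\St H)_1=\OO({\mathsf a}_1+r{\mathsf a}_2/L),\qquad(\St H)'=\OO({\mathsf a}_2+r{\mathsf a}_1/L),
$$
$$
r\na'\big((\St H)_1-G*H_1\big)=\OO\big(r({\mathsf a}_1+{\mathsf a}_2)/\ell\big).
$$
The bound $|\St H|\lesssim{\mathsf a}_1+{\mathsf a}_2$ holds for all $x'$.
\end{prop}

\noindent{\bf Proof.} Derivatives commute with $\St$, so we only estimate sizes. The kernel $\St_{ml}(x)$ is bounded by $C/|x|$, and the integral of $1/|x|$ over $|x'|\lesssim r$, $|x|\le\ell$ is $\lesssim r^2$. The entries $\St_{1j}=\St_{j1}$ are odd in $x_1$ and bounded by $C|x'|/|x|^2$. In their contribution we may replace $H(x-z)$ by $H(x-z)-H(x_1,x'-z')$, which gains a factor $|z_1|/L$. This proves the first line and the last claim. Moreover $|\na'\St_{11}|\le C/|x|^2$, so replacing $H_1(x-z)$ by $H_1(x_1,x'-z')$ in $\na'\St_{11}*H_1$ makes an error $\lesssim{\mathsf a}_1/L$. It remains to note that $\int\na'\St_{11}dx_1=\na'G+O(1/\ell)$, with no error for the untruncated kernel.\qed

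\subsection{Oscillating sources}
Let $q=\kappa x_1$, $y=x'/w$ and $\mu=\kappa w\ll1$. We take components in the coordinates $(q,y)$ and multiply the force by $w^2$. For a force $H(y)e^{i\xi q}$ the Stokes system is
$$
(n^2-\Delta_y)v+(i\mu^2\xi p,\na_yp)=H,\qquad i\xi v_1+\dv_yv'=0,
$$
where $n=\pm\mu\xi$ has positive real part. The Green function of $n^2-\Delta_y$ is $G_n=K_0(n|y|)/2\pi$, and $G_n*G_n=|y|K_1(n|y|)/(4\pi n)$ has gradient $-\fr12yG_n$. Therefore
$$
\begin{aligned}
v_1&=(G_n-n^2G_n*G_n)*H_1-\tfrac i2\mu^2\xi\,(yG_n)*H',\\
v'&=G_n*H'-\tfrac12(yG_n)*(i\xi H_1+\dv H').
\end{aligned}
$$
On bounded sets $G_n=G+\lambda+O(n)$ with $\lambda=-\fr1{2\pi}\log n+\mathrm{const}$, and $n^2G_n*G_n=\fr1{4\pi}+O(n)$. We are led to the operator
\be
\St^0_\xi H=\Big((G+\lambda-\tfrac1{4\pi})*H_1,\ \ {\mathsf K}*H'-\tfrac{i\xi}2\big(y(G+\lambda)\big)*H_1+\mathrm{const}\Big).
\la{model}
\ee
Here ${\mathsf K}=\fr1{4\pi}(-\log|y|\,\II+y\otimes y/|y|^2)$ is the planar Stokeslet, and the constant is chosen so that the transverse part vanishes at $y=0$. We use these formulas in the disk $\Omega=\{|y|<3\}$, for complex $\xi$ with
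\be
\tfrac18\le|\xi|\le2\mu^{-1/2},\qquad|\operatorname{Im}\xi|\le c|\xi| .
\la{sector}
\ee
Let $H$ be supported in $\Omega$. Then $v-(0,v'(0))-\St^0_\xi H$ is holomorphic in $\xi$, and
\be
\|v-(0,v'(0))-\St^0_\xi H\|_{C^j(\Omega)}\le C_j\mu|\xi|^2\|H\|_{C^{j+1}}.
\la{moderr}
\ee

\subsection{Five strands}
Let $y_1,\dots,y_5$ be the fifth roots of unity, and let $r_0$ be a small absolute constant, to be fixed below. Let $D_l$ be the disk of radius $r_0$ around $y_l$, and let $\mathcal D$ be the union of the five closed concentric disks of radius $2r_0$. We take $g=0$ outside the disks $D_l$, and
$$
g(y)=c\,r_0^{-2}\exp\Big(-\fr1{1-|y-y_l|^2/r_0^2}\Big)\quad\mbox{in }D_l,
$$
with $c$ chosen so that $\int_{D_l}g=2\pi$. The jet driven by the axial force $g$ is $U=G*g$. Outside the disks,
\be
U(y)=-\log|1-y^5|=\re y^5+O(|y|^{10}).
\la{U}
\ee
On $\mathcal D$ we have $U=\log(1/r_0)+O(1)$ and $|\na U|\le C/r_0$. Thus the strands move much faster than the fluid at the center. We put $g_\e=g+\e$. Separating the points where the exponent in $g$ is below $-\LL^2$, we see that $g=\OO(g_\e)$.

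A wave at rest with respect to the center bends the moving strands. We will see that their reaction to a velocity $v(y)e^{i\xi q}$ is the force
$$
\mathcal P_\xi v=\fr{Zg}U\Big(i\xi v+\fr{\na U\cdot v'}U\,e_1\Big),
$$
where the stiffness $Z$ is large. We put $\mm=\sqrt{1+Zg}$.

\begin{prop}\la{res}
If $r_0$ is small enough, there are $c,C>0$ with the following property. Let $Z\ge C$, $\mu\le c$, and let $\xi$ satisfy (\ref{sector}). For $H\in L^2$ supported in $\mathcal D$ and $V\in\mathbb C^2$, the equation
\be
v=\St^0_\xi(\mathcal P_\xi v+H)+(0,V)
\la{reseq}
\ee
has a unique solution. It is holomorphic in $\xi$, and
\be
\|\mm v\|_{L^2(\Omega)}\le C|\xi|\big(\|H/\mm\|_{L^2}+|V|\big).
\la{resest}
\ee
\end{prop}

\noindent{\bf Proof.} The operator $\St^0_\xi\mathcal P_\xi$ is compact on $L^2(\Omega)$ and holomorphic in $\xi$, so we only need the a priori bound. Put $h=i\xi v_1$, ${\mathsf g}=|\xi|Zg/U$ and ${\mathsf c}=i\xi/|\xi|$. Then
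\be
\begin{gathered}
-\Delta h=\mathcal F:={\mathsf c}{\mathsf g}(h+\na\log U\cdot v')+i\xi H_1,\\
-\Delta v'+\na p=\mathcal F':={\mathsf c}{\mathsf g}v'+H',\qquad\dv v'=-h .
\end{gathered}
\la{brink}
\ee
We show that $\|(h,v')\|_{H^1(\Omega)}+\|\sqrt{\mathsf g}\,(h,v')\|_{L^2}$ is bounded by the right hand side of (\ref{resest}). If not, there is a sequence along which this norm equals one, while $|\xi|(\|H/\mm\|_{L^2}+|V|)\to0$, $Z\to\infty$, $|\lambda|\to\infty$ and ${\mathsf c}\to\pm i$. We pass to weak limits $h_\infty,v'_\infty$. They vanish on the disks $D_l$.

We show first that the limits vanish everywhere. The distributions $\mathcal F$ are bounded in $H^{-1}$ and supported in $\mathcal D$. By (\ref{model}), $\lambda\int\mathcal F$ is bounded, so $\int\mathcal F\to0$. Thus $h_\infty$ extends to the plane, is harmonic outside the disks and is bounded at infinity. Hence $h_\infty=0$. It follows that $\mathcal F\rightharpoonup0$ and $\lambda\int\mathcal F\to0$, so the axial force contributes only a constant to $v'_\infty$. The field ${\mathsf K}*\mathcal F'$ is the perpendicular gradient of a biharmonic potential of $\curl\mathcal F'=-\Delta\curl v'$. This distribution has mean zero, is supported in $\mathcal D$, and is bounded in $H^{-2}$. Therefore $v'_\infty$ is a divergence-free Stokes flow outside the disks, and for some $\mathsf F\in\mathbb C^2$,
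$$
v'_\infty(0)=0,\qquad v'_\infty={\mathsf K}(y){\mathsf F}+\mathrm{const}+O(1/|y|)\quad\mbox{at infinity}.
$$
Let ${\mathsf K}_l$ be the convolution of ${\mathsf K}$ with the uniform probability measure on $\pa D_l$. On $D_l$ it equals $c_0\II$, with $c_0=\fr1{4\pi}(\log(1/r_0)+\fr12)$. The exterior Stokes flow $\varphi=v'_\infty-\fr15\sum{\mathsf K}_l{\mathsf F}$ carries no net force. So its Dirichlet integral is at most that of any divergence-free field which agrees with it on the disks and is constant near infinity. On $D_l$ the field $\varphi+c_0{\mathsf F}/5$ is the contribution of the other four disks, which is smooth and $O(|{\mathsf F}|)$ in $|y-y_l|<\fr13$. Cutting off its stream function, we get $\|\na\varphi\|_{L^2}\le C|{\mathsf F}|$, with $C$ independent of $r_0$. By the Poincar\'e inequality on dyadic disks and interior regularity, $\varphi(0)$ differs from the mean of $\varphi$ on $D_1$ by at most $C\sqrt{\log(1/r_0)}\,|{\mathsf F}|$. But $\varphi(0)=O(|{\mathsf F}|)$, while this mean is $-c_0{\mathsf F}/5+O(|{\mathsf F}|)$. For small $r_0$ this forces ${\mathsf F}=0$, and then $v'_\infty=0$.

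Thus $(h,v')\to0$ in $L^2(\Omega)$, and with all derivatives away from $\mathcal D$. It remains to exclude concentration of energy. We work in the disk of radius $4r_0$ around $y_l$, which we take as origin, and put
$$
I_1^2=\|\na h\|^2+\|\sqrt{\mathsf g}\,h\|^2,\qquad I_2^2=\|\na v'\|^2+\|\sqrt{\mathsf g}\,v'\|^2 ,
$$
with $L^2$ norms on this disk. The constants below do not depend on $r_0$. We test the first equation in (\ref{brink}) with $\bar h$ times a cutoff which equals one for $|y|\le3r_0$. Because ${\mathsf c}\to\pm i$, the two quadratic terms cannot cancel, and
$$
I_1\le\fr C{r_0\log(1/r_0)}I_2+o(1).
$$
The field ${\mathsf z}=y\int_0^1h(ty)\,t\,dt$ has divergence $h$. Since ${\mathsf g}(y)\le2{\mathsf g}(ty)$, Minkowski's inequality gives
$$
\|{\mathsf z}\|=o(1),\qquad\|\na{\mathsf z}\|+\|\sqrt{\mathsf g}\,{\mathsf z}\|\le Cr_0I_1+o(1).
$$
We cut off the stream function of $v'+{\mathsf z}$ in the same way, and test the second equation with the conjugate of the resulting divergence-free field. This gives $I_2\le Cr_0I_1+o(1)$. For small $r_0$ the two inequalities imply $I_1,I_2\to0$, a contradiction.\qed

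\smallskip
We fix $r_0$ from now on. Suppose that $Z\e\le1$. Then $\mm=\OO(\mm)$, and the coefficients of $\mathcal P_\xi$ are $\OO(|\xi|\mm^2)$. The derivative $\pa^\alpha v$ solves (\ref{reseq}) with data $\pa^\alpha H+[\pa^\alpha,\mathcal P_\xi]v$ and $\pa^\alpha v'(0)$. The latter is bounded by $C\|v\|_{L^2(\Omega)}$, because $v'$ is biharmonic near the origin. Induction on $|\alpha|$, the Sobolev inequality for $\mm v$, and Cauchy's estimates give, for real $\xi$ with $\fr14\le|\xi|\le\mu^{-1/2}$,
\be
\mm\,|\pa_\xi^j\pa_y^\alpha v|\lesssim|\xi|^{C_\alpha}\Big(|V|+\sum_{|\alpha'|\le|\alpha|+2}\|\mm^{-1}\pa^{\alpha'}H\|_{L^\infty}\Big).
\la{ressym}
\ee

\section{A filament}

We fix a configuration of level $\e$ and work in its moving frame. The equations are invariant under time dependent rigid motions, and by (H1) all derivatives of $u$ are $\lesssim1$ near $J(t)$. In this section the admissible derivatives are $\pa_t$, $\pa_1$ and $\na_y$, with $y$ defined below.

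Consider the particles that lie within distance $\Lambda^{-10}$ of $a_c$ at time $t_0$. By (H1), (H4) and Gronwall's inequality, they have $|\na X_{s,t}|\le2\Lambda$ for $s,t\le t_0$, and all derivatives of these flow maps are $\lesssim1$. By (\ref{conf}), the same is true of ${\mathsf C}$ and ${\mathsf C}^{-1}$. From now on we only use the part of $J$ made of such particles.

We will use repeatedly the following observation. Let
\be
D_0\varphi={\mathsf A}\varphi+\psi ,
\la{lin}
\ee
where ${\mathsf A}(x_1,t)=\OO(1)$ and its forward propagators along trajectories are $\lesssim1$. If $\psi$ and $\varphi(t_0)$ are $\OO({\mathsf w})$, with a weight ${\mathsf w}$ that depends only on $y$, then $\varphi=\OO({\mathsf w})$. Indeed, $\pa_1^j\varphi$ solves an equation with matrix ${\mathsf A}-j\pa_1b$ and with lower order sources. Its propagator has the extra factor $(P(s)/P(t))^j\le\Lambda^j$. Time derivatives are read from the equation. In particular, the functions $\log P$, $(\sqrt PW_0)^{\pm1}$ and the label $a(x_1,t)$ (the position at time $t_0$) are all $\OO(1)$.

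We introduce coordinates $(x_1,y)$, $|y|\le4$, by
$$
x'=Wy,\qquad W=\de^{12}W_0{\mathsf N},\qquad r=\de^{12}P^{-1/2}.
$$
The constant matrix ${\mathsf N}$, with $\det{\mathsf N}=1$ and $|{\mathsf N}|\lesssim1$, will be chosen shortly. We have $W=\OO(r)$, $W^{-1}=\OO(1/r)$ and $\det W=r^2$. A hat denotes components in these coordinates. Because $u'=Bx'+O(|x'|^2)$, the velocity of the particles is $\hat u=be_1+\OO(r)$, and
$$
\na\hat u={\mathsf G}+\begin{pmatrix}\OO(r)&\OO(r^2)\\ \OO(r)&\OO(r)\end{pmatrix},\qquad{\mathsf G}=\na\hat u|_{y=0}=\begin{pmatrix}\pa_1b&\OO(r)\\0&0\end{pmatrix}.
$$
We look for new polymer in the form
$$
\rho_b=c_*R,\qquad\hat\sigma_b=c_*{\mathsf D}S{\mathsf D},\qquad{\mathsf D}=\mathrm{diag}(P,Q,Q),\qquad Q=\de^6P+1/r ,
$$
with a constant $c_*>0$. Note that
$$
\de^6\le Q/P\lesssim\de^{-12},\qquad rQ/P\lesssim1,\qquad rQ\ge1 .
$$
For a velocity $u+v_b$ with $\hat v_b=\OO(\eta)$, the equations (\ref{ob}) become
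\be
\begin{gathered}
D_0R=-h\cdot\na R,\\
D_0S-{\mathsf A}S-S{\mathsf A}^T+\beta(S-R\,\II_0)=-h\cdot\na S+{\mathsf A}_1S+S{\mathsf A}_1^T+R\,\II_1 .
\end{gathered}
\la{RS}
\ee
Here $h=\hat u+\hat v_b-be_1$, $\II_0={\mathsf D}^{-1}\hat\II\,{\mathsf D}^{-1}|_{y=0}=\OO(1)$, and
$$
{\mathsf A}={\mathsf D}^{-1}({\mathsf G}{\mathsf D}-D_0{\mathsf D})=\begin{pmatrix}0&\OO(1)\\0&-D_0\log Q\end{pmatrix}.
$$
The inequalities above give $h,{\mathsf A}_1,\II_1=\OO(\de^6)$, and these coefficients are affine in $\hat v_b$. The matrix ${\mathsf A}$ is triangular and $Q(s)\lesssim Q(t)$ for $s\le t$. Hence the observation (\ref{lin}) applies to the left hand side of (\ref{RS}).

Let $S_0(x_1,t)$ be the value of ${\mathsf D}^{-1}\hat{\mathsf C}\,{\mathsf D}^{-1}$ on the axis. It solves the second equation of (\ref{RS}) with $R=1$ and with zero right hand side, so $S_0=\OO(1)$. By (\ref{conf}), ${\mathsf C}^{11}\gtrsim P^2$ on the axis. Therefore the function
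$$
{\mathsf T}(x_1,t)={\mathsf C}^{11}(x_1,0,t)/P=PS_0^{11}
$$
satisfies ${\mathsf T}=\OO(P)$ and ${\mathsf T}\approx P$. It is proportional to the tension, and it does not depend on ${\mathsf N}$. At time $1$ we start from the position of the particle $a_c$, where ${\mathsf T}\approx1/\e$, and move to the left until ${\mathsf T}$ first drops to half of its value. On the way $P\approx1/\e$, so the label changes by $\lesssim\e$, and the drop must occur. By the mean value theorem there is a point $x_*$ with
$$
P\approx1/\e,\qquad\pa_1{\mathsf T}\approx1/\e,\qquad|a-a_c|\lesssim\e\qquad\mbox{at }(x_*,1).
$$
We choose ${\mathsf N}$ and $c_*$ so that
\be
W(x_*,1)=w\II,\qquad c_*\de^{24}\pa_1{\mathsf T}(x_*,1)=\eta .
\la{choice}
\ee
Then $w=r(x_*,1)\approx\de^{12}\e^{1/2}$ and $c_*\le\e$. The new polymer is prescribed at time $t_0$ by
\be
\rho_b=c_*\chi\big(\Lambda^{11}(x_1-a_c)\big)g(y),\qquad\sigma_b=\rho_b{\mathsf C}.
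\la{seed}
\ee

By (H1), $P\approx1$ for $t\le t_0+2\Lambda^{-2}$, so this time is smaller than $1$. Let $\chi_0(t)=\OO(1)$ vanish for $t\le t_0$ and equal one for $t\ge t_0+\Lambda^{-2}$. We close the system by setting
\be
v_b=\St(\chi_0\dv\sigma_b).
\la{vb}
\ee
If $S=\OO(1)$, then $r^2\hat\sigma_b=\OO(c_*\de^{24}P+c_*)=\OO(\eta)$. In Cartesian components this gives $(\dv\sigma_b)_1=\OO(\eta/r^2)$ and $(\dv\sigma_b)'=\OO(\eta/r)$. The radius $r$ varies by at most a factor two over lengths $4\ell$. Proposition \ref{slender} with $L=1$ gives $\hat v_b=\OO(\eta)$, as required.

Given $(R,S)=\OO(g_\e)$, we compute $v_b$ and the right hand side of (\ref{RS}), and solve for a new pair with the data (\ref{seed}). This map satisfies (\ref{iter}) with $c=6$, relative to the weight $g_\e$. It preserves the support of (\ref{seed}) in the variables $(a,y)$. The iteration principle gives a solution up to negligible errors, with
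\be
(R,S)=\chi\big(\Lambda^{11}(a-a_c)\big)g(y)\,(1,S_0)+\OO(\de^6g_\e).
\la{lead}
\ee

\begin{prop}\la{fil}
The pair $(\rho_b,\sigma_b)$ solves (\ref{ob}) with velocity $u_b=u+v_b$ on $[t_0,1]$, up to negligible errors.

(i) Along any trajectory of $u_b$ that meets $\{|a-a_c|\le2\Lambda^{-11},\ |y|\le3\}$, the variables $(a,y)$ change by $\lesssim\de^6$ and the flow maps are moderate. This remains true after a negligible change of $u_b$.

(ii) In the box $|x_1-x_*|\le4\de^6$, $1-t\le\de^6$, $|x'|\le3w$, redefine $y=x'/w$ and take $\de^6\pa_t$, $\de^6\pa_1$, $\na_y$ as admissible derivatives. Then, for a constant ${\mathsf t}\approx1$,
$$
\begin{gathered}
w^2\sigma_b^{11}={\mathsf t}\eta\,g+\OO(\de^6\eta g_\e),\qquad w\sigma_b^{1j},\ \sigma_b^{ij}=\OO(\eta g_\e),\qquad\rho_b=\OO(\e),\\
u_{b,1}(x,t)-u_{b,1}(x_1,0,t)=\eta\,U(y)+\OO(\de^6\eta),\qquad u_b'=\OO(w).
\end{gathered}
$$
\end{prop}

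\noindent{\bf Proof.} Along trajectories $\dot a=h_1\pa_1a$ and $\dot y=h'$, and both are $\OO(\de^6)$. Also $|\na\hat u_b|\le|\pa_1b|+1$. By (H3), the gradient of the flow in the coordinates $(x_1,y)$ is at most $3\e^{-300}$. Higher derivatives are then moderate by Gronwall's inequality. This proves (i).

In the box of (ii) the cutoffs equal one, $Q/P\le2\de^6$, and the axial force is
$$
r^2(\dv\sigma_b)_1=\pa_1(r^2\hat\sigma_b^{11})+\pa_{y_j}(r^2\hat\sigma_b^{1j})=c_*\de^{24}(\pa_1{\mathsf T})\,g+\OO(\de^6\eta)
$$
by (\ref{lead}). With the new admissible derivatives, $W$, ${\mathsf T}$ and $\pa_1{\mathsf T}$ equal their values at $(x_*,1)$ up to relative errors $\OO(\de^6)$. In particular, the two definitions of $y$ differ by $\OO(\de^6)$, and this changes $g$ by $\OO(\de^6g_\e)$. The claims follow from (\ref{choice}), (\ref{lead}) and Proposition \ref{slender}, with ${\mathsf t}=({\mathsf T}/\pa_1{\mathsf T})(x_*,1)$.\qed

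\section{A travelling wave}

We now act on the filament in the box of Proposition \ref{fil}. We put
$$
\Gamma=\de^{-5},\qquad\kappa=\de^{-17}/\eta,\qquad\nu=\fr1{\kappa\de^6}=\de^{11}\eta,\qquad\mu=\kappa w,\qquad Z={\mathsf t}\kappa .
$$
Then $\mu\le\e^{1/3}$, $Z\approx\kappa$, and $\kappa g_\e\lesssim\mm^2\lesssim\kappa$. Let $\bar x(t)$ be the Taylor polynomial of degree $A$ at $t=1$ of the solution of $\dot x=u_{b,1}(x,0,t)$, $x(1)=x_*$. We use the variables
$$
q=\kappa(x_1-\bar x(t)),\qquad s=\nu q,\qquad y=x'/w,\qquad\tau=M+(t-1)/\de^{12}
$$
in the region $|s|\le3$, $|y|\le3$, $-1\le\tau\le M$. Velocities are written in the coordinates $(q,y,\tau)$. Stresses and forces are written in the coordinates $(q,y)$ and multiplied by $\de^{12}w^2$, so the Stokes system has the form used in the third section. By Proposition \ref{fil}, the velocity $u_b$ becomes
\be
{\mathsf u}=\big({\mathsf b}(s,\tau)+\Gamma U(y)\big)e_1+{\mathsf d},\qquad{\mathsf d}_1=\OO(\de),\qquad{\mathsf d}',\ \nu{\mathsf b},\ {\mathsf b}(0,\tau)=\OO(\de^{12}).
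\la{baseu}
\ee
The stress $\sigma_b$ becomes a stress $\Sigma_b$, with force $H_b=\dv\Sigma_b$, such that
\be
\Sigma_b^{11}=\Gamma Zg+\OO(\de\kappa g_\e),\qquad\Sigma_b^{1j},\ H_{b,1}=\OO(\Gamma g_\e),\qquad\Sigma_b^{ij},\ H_b'=\OO(\eta g_\e).
\la{bases}
\ee
These are functions of $(s,y,\tau)$, and the derivatives in these variables are admissible.

\subsection{Profiles}
Let the phase $\theta(q,\tau)$ solve $(\pa_\tau+{\mathsf b}\pa_q)\theta=0$, $\theta(q,0)=q$. Then $\theta_q=1+\OO(\de^{12})$ as a function of $(s,\tau)$, and $\theta=q+\OO(\de^{12})$ for $|q|\le4$. Our unknowns are \emph{profiles} $\varphi(s,\theta,y,\tau)$, which are $2\pi$-periodic in $\theta$ and are evaluated at $s=\nu q$, $\theta=\theta(q,\tau)$. The derivatives in all their variables are admissible. We write $\varphi=\bar\varphi+\tilde\varphi$, where $\bar\varphi$ is the mean in $\theta$ and $\tilde\varphi$ is the oscillating part. On profiles, $\pa_q$ acts as $\theta_q\pa_\theta+\nu\pa_s$, and $\pa_\tau+{\mathsf b}\pa_q$ acts as $\pa_\tau+\nu{\mathsf b}\pa_s$. The translation $q\mapsto q+h$ acts as
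$$
(s,\theta)\mapsto\Big(s+\nu h,\ \theta+\int_0^h\theta_q(s+\nu h',\tau)\,dh'\Big).
$$
This defines compositions and convolutions of profiles. A translation commutes with taking the mean, and changes the bounds on derivatives by powers of $1+|h|$.

We will apply Fourier multipliers in $q$ to oscillating profiles with compact support in $s$. The part of such a profile with frequencies $|\xi|\le\fr12$ is negligible, because the phases $j\theta-\xi q$, $j\ne0$, are not stationary and each integration by parts gains a factor $\nu$. The part with $|\xi|\ge\fr12\mu^{-1/2}$ is negligible by smoothness. We therefore cut off all multipliers smoothly to $\fr14\le|\xi|\le\mu^{-1/2}$. A multiplier with bounds like (\ref{ressym}) is a superposition of translations with a rapidly decaying kernel, applied to finitely many derivatives. So it obeys the same weighted bounds on profiles. We also cut off the translations at $|h|\sim\de/\nu$, with negligible error. Then a multiplier enlarges supports in $s$ by at most $\de$, and so does $\St$. Finally, the kernel of $\St$ differs from the untruncated one by a kernel that is smooth at scale $\ell$, and $\kappa\ell\ge1/\eta$. The effect of this difference on oscillating profiles is negligible, and so is the effect of $\mathcal E$.

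\subsection{The equations}
We add a velocity $v$ to ${\mathsf u}$. As in the Lagrangian mean theory of waves \cite{am}, we describe its effect by a displacement $\Phi=\mathrm{id}+\phi$, defined for $y\in\mathcal D$. The new density and stress are $\rho_b\circ\Phi^{-1}$ and $\Phi_*\Sigma$, with $\Sigma=\Sigma_b+\Theta$. The correction $\Theta$ accounts for the term $\beta\rho\II$. In view of (\ref{piola}), with $\II_\mu=\mathrm{diag}(\mu^2,1,1)$, we require
\begin{gather}
\pa_\tau\phi+{\mathsf u}\cdot\na\phi=({\mathsf u}+v)\circ\Phi-{\mathsf u},\la{phi}\\
(\pa_\tau+L_{\mathsf u}+\beta\de^{12})\Theta=\beta\de^{24}\rho_b(\Phi^*\II_\mu-\II_\mu),\la{Theta}\\
H=\big(\dv\Sigma+\dv(\Sigma\na\phi)\big)\circ\Phi^{-1}-H_b,\la{H}\\
v=\St H+(0,E).\la{v}
\end{gather}
The oscillating profile $E$ does not depend on $y$. It is the cross flow that the external force will supply, and we choose it so that the line (\ref{z}) is material.

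Let $\chi_1$ vanish on $(-\infty,-2]$ and equal one on $[-1,\infty)$. Let $\chi_2$ equal one on $[-\fr52,\fr52]$ and be supported in $(-3,3)$. For $|\theta|\le\pi$ we regard $q$ as a function of $(\theta,\tau)$, set
$$
Y(\theta,\tau)=\de\,\chi_1(\Lambda\tau)\chi_2(\theta)\,z(q,\Lambda\tau),
$$
and extend $Y$ periodically. We define
$$
\mathcal V=\chi(s)\Big\{\pa_\tau Y+\big[\theta_q(\Gamma U+{\mathsf d}_1+v_1)\pa_\theta Y-\chi_1(\Lambda\tau){\mathsf d}'-v'\big]_{y=Y}+\tilde v'|_{y=0}\Big\}.
$$
Let $\psi(\theta)$ be smooth and periodic, with mean one, and vanish for $|\theta|\le\fr52$. The last equation is
\be
\tilde v'|_{y=0}=V:=\mathcal V-\bar{\mathcal V}\psi ,
\la{V}
\ee
that is, $E=V-(\St\tilde H)'|_{y=0}$. For $|q|\le2.4$ and $\Lambda\tau\ge-1$ it says that ${\mathsf d}'+v'=\pa_\tau Y+\dot\theta\,\pa_\theta Y$ on $y=Y$, where $\dot\theta$ is the derivative of the phase along ${\mathsf u}+v$. So the straight segment $y=\de z(q,\Lambda\tau)$ is carried by the flow.

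\begin{prop}\la{wave}
The equations (\ref{phi})--(\ref{V}) have a solution, up to negligible errors, which is supported in $|s|\le2$, $\Lambda\tau\ge-2$. It obeys $E=\OO(\kappa)$ and
\be
\begin{gathered}
\tilde v=\OO(\de/\mm),\qquad\bar v_1=\OO(\de^{1.4}),\qquad\bar v'=\OO(\de^{6.8}),\\
\tilde\phi=\OO(\de^6/\mm),\qquad\bar\phi_1=\OO(\de^{1.2}),\qquad\bar\phi'=\OO(\de^{6.6}),\\
\Theta^{11}=\OO(\e^{1/2}),\qquad\Theta^{1j}=\OO(\e^{1/2}\de^6),\qquad\Theta^{ij}=\OO(\e^{1/2}\de^{12}).
\end{gathered}
\la{sizes}
\ee
\end{prop}

\noindent{\bf Proof.} We use the iteration principle, with each unknown measured relative to its size in (\ref{sizes}). Let $(v,\phi,\Theta)$ obey (\ref{sizes}). We expand every expression by Taylor's formula in the oscillating unknowns, keeping the means fixed. The coefficients in (\ref{phi})--(\ref{H}) do not depend on $\theta$. Hence the term of order zero does not depend on $\theta$, the term of order one has mean zero, and the remainder is quadratic. We also use that $\mm\circ\Phi\approx\mm$, and that $\pa_q$ gains a factor $\nu$ when it falls on a mean.

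\emph{The displacement.} Let $\mathcal B\phi=U\pa_q\phi-(\na U\cdot\phi')e_1$. On profiles, (\ref{phi}) reads
$$
\pa_\tau\phi+\Gamma\mathcal B\phi=v+\mathcal N,
$$
where
$$
\begin{aligned}
\mathcal N={}&(v\circ\Phi-v)+\Gamma(U\circ\Phi-U-\na U\cdot\phi')e_1\\
&+({\mathsf b}e_1+{\mathsf d})\circ\Phi-({\mathsf b}e_1+{\mathsf d})-\nu{\mathsf b}\pa_s\phi-{\mathsf d}\cdot\na\phi .
\end{aligned}
$$
The largest oscillating term is $\bar\phi_1\pa_q\tilde v=\OO(\de^{2.2}/\mm)$. The largest contributions to the mean come from $\tilde\phi\cdot\na\tilde v$ and $\Gamma|\tilde\phi|^2$, and both are $\OO(\de^7)$. By (\ref{baseu}), the second line has oscillating part $\OO(\de^7/\mm)$ and mean $\OO(\de^7)$. Thus
\begin{gather}
\Gamma\mathcal B\tilde\phi=\tilde v+{\mathsf R}_1,\qquad{\mathsf R}_1=\tilde{\mathcal N}-\pa_\tau\tilde\phi=\OO(\de^2/\mm),\la{osc1}\\
\pa_\tau\bar\phi=\bar v+\Gamma(\na U\cdot\bar\phi')e_1+\OO(\de^7)=\big(\OO(\de^{1.4}),\OO(\de^{6.8})\big).\la{mean1}
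\end{gather}
We define the new $\bar\phi$ by integrating the right hand side of (\ref{mean1}) from $\tau=-1$. Since $M\lesssim1$, this gains a factor $\de^{0.2}$ over (\ref{sizes}).

\emph{The correction $\Theta$.} The right hand side of (\ref{Theta}) is $\OO(\e)$. The entries $\na_y{\mathsf u}_1$ of $\na{\mathsf u}$ are $\OO(\Gamma)$, the entries $\pa_q{\mathsf u}'$ are $\OO(\nu)$, and the others are $\OO(\de^{12})$. With the weights in (\ref{sizes}), every term of (\ref{Theta}) other than $(\pa_\tau+\Gamma U\theta_q\pa_\theta)\Theta$ therefore gains a factor $\de$. We define the new $\bar\Theta$ by inverting $\pa_\tau$. We define the new $\tilde\Theta$ by inverting $\Gamma U\theta_q\pa_\theta$, with $\pa_\tau\tilde\Theta$ treated as a source. Both gain at least a factor $\de$.

\emph{The force.} By (\ref{bases}) and $\Gamma\kappa\nu^2=\eta$,
$$
\dv(\Sigma_b\na\tilde\phi)=\Gamma Zg\,\pa_q^2\tilde\phi+\OO(\de^7\mm),\qquad\dv(\Sigma_b\na\bar\phi)=\OO(\eta).
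$$
The main term is $\OO(\de\mm)$. Composing it with $\Phi^{-1}$ changes it by an oscillating term $\OO(\de^{2.2}\mm)$ and a mean $\OO(\de^7)$. In the last bound the weights $\mm$ and $1/\mm$ cancel. The difference $H_b\circ\Phi^{-1}-H_b$ has oscillating part $\OO(\de\mm/\kappa)$. Its mean has axial component $\OO(\Gamma\de^{6.6})$ and transverse component $\OO(\eta)$. The terms containing $\Theta$ are $\OO(\e^{1/2})$. So $H$ is supported inside $\mathcal D$, and
\be
\tilde H=\Gamma Zg\,\pa_q^2\tilde\phi+{\mathsf R}_2,\qquad{\mathsf R}_2=\OO(\de^2\mm),\qquad\bar H=\big(\OO(\de^{1.6}),\OO(\de^7)\big).
\la{force}
\ee
We define the new $\bar v$ as $\St\bar H$. We apply Proposition \ref{slender} with $r=w$ and $L=\de^6$. In the present units, an axial force contributes to the transverse velocity with a factor $\nu$, and a transverse force contributes to the axial velocity with a factor $\mu^2\nu$. Hence $\St\bar H=(\OO(\de^{1.6}),\OO(\de^7))$, which again gains $\de^{0.2}$.

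\emph{The oscillating parts.} By (\ref{U}), $\Gamma U(Y)=\OO(1)$. Hence $V=\OO(\de)$, and the terms of $V$ that contain $v$ are $\OO(\de^2)$. By (\ref{moderr}), the equations (\ref{v}) and (\ref{V}) give
\be
\tilde v=\St^0(\Gamma Zg\,\pa_q^2\tilde\phi+{\mathsf R}_2)+(0,V)+{\mathsf R}_3 ,
\la{osc2}
\ee
where $\St^0$ is the multiplier (\ref{model}), and ${\mathsf R}_3=\OO(\mu\kappa)=\OO(\de^2/\mm)$ is linear in $\tilde H$. We compute ${\mathsf R}_1,{\mathsf R}_2,{\mathsf R}_3,V$ from the given unknowns, and define the new $(\tilde v,\tilde\phi)$ as the solution of the linear system (\ref{osc1}, \ref{osc2}). Since $U\ge1$ on $\mathcal D$, the operator $\mathcal B$ is inverted by a multiplier, and $Zg\,\pa_q^2\mathcal B^{-1}$ is the multiplier $\mathcal P$ with symbol $\mathcal P_\xi$. So $\tilde v-{\mathsf R}_3$ solves (\ref{reseq}), with force $\mathcal P({\mathsf R}_1+{\mathsf R}_3)+{\mathsf R}_2=\OO(\de^2\mm)$. By (\ref{ressym}), the part of $V$ that does not contain $v$ produces $\tilde v=\OO(\de/\mm)$ and $\tilde\phi=\OO(\de^6/\mm)$. All the other data produce terms that are smaller by a factor $\de$.

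We have defined a map $\mathcal M$ such that $\mathcal M(0)$ obeys (\ref{sizes}), and every term that depends on the unknowns gains $\de^{0.2}$. By Taylor's formula, each such term is obtained by linear operations from products of derivatives of the unknowns and of fixed coefficients, evaluated at displaced points. The same estimates therefore apply to differences, and (\ref{iter}) holds with $c=0.2$. The source is supported in $|s|\le1$, $\Lambda\tau\ge-2$, and each of the at most $\LL$ iterations enlarges the support in $s$ by $O(\de)$. The bound on $E$ follows from (\ref{force}) and (\ref{V}).\qed

\section{Blow up}

We return to the physical variables. The cross flow $E$ has a stream function $\psi_E$ which is linear in $x'$. We put
\be
v_w=\St H+\big(0,\na'^\perp(\chi(|x'|/\ell)\psi_E)\big).
\la{vw}
\ee
This field is exactly divergence-free, and it agrees with $v$ for $|y|\le3$, up to a negligible error. By (\ref{phi}), $\log\det\na\Phi$ is transported by ${\mathsf u}$ with a negligible source. So it is negligible near the support of the polymer, and (\ref{piola}) holds up to negligible errors. Extending $\Phi$ by the identity and $\Theta$ by zero, we obtain a pair
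$$
(\rho_w,\sigma_w)=(\rho_b\circ\Phi^{-1},\ \Phi_*(\sigma_b+\Theta)).
$$
Up to negligible errors, it solves (\ref{ob}) on $[t_0,1]$ with velocity $u+v_b+v_w$, and $\dv\sigma_w=\dv\sigma_b+H$. It remains to put all the errors into the force.

\begin{prop}\la{step}
For each $N$ there is $\e(N)>0$ such that every configuration of level $\e\le\e(N)$ has a successor of level $\e_+$ with
\be
\|F_+-F\|_{C^N(\Rr^3\times[0,1])}+\|\rho_{0,+}-\rho_0\|_{C^N(\Rr^3)}+\|u_+-u\|_{L^\infty}\le1/\Lambda ,
\la{small}
\ee
\be
\sigma_+\ge\sigma,\qquad\|\sigma_+(\cdot,1)\|_{L^p}\ge\e^{\fr1N+\fr1p-1}\quad(1\le p\le\infty).
\la{large}
\ee
The differences $u_+-u$ and $p_+-p$ are supported in $t\ge t_0$, within distance $1/\Lambda$ of $J(t)$. The new segment $J_+(t)$ lies in the same set. Its length and $1-t_{0,+}$ are at most $1/\Lambda$.
\end{prop}

\noindent{\bf Proof.} \emph{The velocity.} The field $v_b+v_w$ is moderate, and it is supported in $t\ge t_0$, within distance $2\ell$ of $J(t)$. In the fixed frame, we convolve it with a Gevrey mollifier of order two and of width $\exp(-\LL^{5/4})$, which uses only past times. This is a negligible change.

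We put $t_{0,+}=1-M\de^{12}$, which is the time $\tau=0$. The new frame is obtained from the old one by the translation to the point $q=0$ of the line $y=\de z(q,\Lambda\tau)$, and the smallest rotation that takes the axis to this line. By (\ref{V}), the transverse velocity on the new axis is negligible for $|q|\le2.4$, $\Lambda\tau\ge-1$. We remove it for $|q|\le2$, $\tau\ge0$, by cutting off its linear stream function as in (\ref{vw}), with Gevrey cutoffs in space and time. This is another negligible change, and we call the result $u_+$. We have used a fixed number of products, derivatives and compositions of Gevrey functions. So the Gevrey constants of $u_+$ and of the new frame are at most $\exp(C\LL^{5/4})\le\Lambda_+$, which is (H1). The last claim of Proposition \ref{slender}, with (\ref{force}) and the bound on $E$, gives $|u_+-u|\lesssim\de$.

\emph{The polymer.} Let $(\rho^\sharp,\sigma^\sharp)$ be the exact solution of (\ref{ob}) on $[0,1]$, with velocity $u_+$ and with the values (\ref{seed}) at time $t_0$. Since $u_+=u$ for $t\le t_0$, we have $\sigma^\sharp(0)=\rho^\sharp(0)\II\ge0$. By Proposition \ref{fil} (i) and (\ref{phi}), the flow of $u_+$ is moderate along every trajectory that meets the support of $(\rho_w,\sigma_w)$. By Duhamel's formula, $(\rho^\sharp,\sigma^\sharp)-(\rho_w,\sigma_w)$ is negligible for $t\ge t_0$. By (H2), $u_+=u$ near the support of $\rho$. Therefore
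$$
\rho_+=\rho+\rho^\sharp,\qquad\sigma_+=\sigma+\sigma^\sharp
$$
solves (\ref{ob}) exactly with velocity $u_+$. At time $1$, in the region $2\le|s|\le3$, Proposition \ref{fil} (ii) gives $\sigma^{\sharp,11}\gtrsim\eta/w^2$ on a set of measure $\gtrsim\de^6w^2$. Since $w^2\le\e$ and $\eta=\e^{1/A}$, we get (\ref{large}).

\emph{The force.} We add to $p$ the pressures that accompany $v_b$ and $\St H$ in (\ref{trunc}), and we define $F_+$ by (\ref{stokes}). Up to negligible terms,
$$
F_+-F=-(1-\chi_0)\dv\sigma^\sharp+\mathcal E*(\chi_0\dv\sigma_b+\bar H)-\Delta(v_w-\St H).
$$
In the first term the new polymer has not yet been stretched: its amplitude is $\lesssim\e$ and its width is $\approx\de^{12}$. The $C^N$ norms of this term and of $\rho^\sharp(0)$ are $\lesssim\e\de^{-12(N+1)}$. In the second term, the integral of the absolute value of the force over a cross section is $\lesssim\eta$, and each derivative costs at most $\de^{-12}$. Its $C^N$ norm is $\lesssim\eta\ell^{-2}\de^{-12N}$. In the third term the cross flow has physical size $\lesssim w\kappa\de^{-12}$, and each derivative costs at most $\kappa$. Its $C^N$ norm is $\lesssim w\kappa^{N+4}$. By (\ref{param}), all three bounds are $\lesssim\de$. By (H1) they remain so in the fixed frame. This proves (\ref{small}).

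\emph{The new segment.} For $\tau\ge0$ and $|q|\le2$ the line $y=\de z(q,\Lambda\tau)$ is material. By (\ref{U}), (\ref{baseu}) and (\ref{sizes}), its particles obey
$$
\dot q=\re z^5+\OO(\de).
$$
The deviation ${\mathsf n}=y-\de z$ obeys $\dot{\mathsf n}=u_+'-\de\pa_\tau z-\de\zeta\dot q$. Its linearization at ${\mathsf n}=0$ is
$$
\dot{\mathsf n}=-\de\zeta\,\Gamma\na U(\de z)\cdot{\mathsf n}+\OO(\de){\mathsf n}=-5\zeta\re(z^4{\mathsf n})+\OO(\de){\mathsf n}.
$$
We apply Proposition \ref{wag} with $\omega=\Lambda$, and take $J_+(t_{0,+})=\{|q-q_c|\le\fr12\}$. The physical slope of the line and its derivative in $\tau$ are $\lesssim\mu$. So $q/\kappa$ and $w{\mathsf n}$ measure length along the line and distance from it, up to factors $1+\OO(\mu)$. This gives (H3) at level $\e_+=e^{-M}$. The segment has initial length at least $1/\kappa$, and length at most $3/\kappa$ at all times. Its distance to the support of $\rho^\sharp$ is at least $w/2$, and its distance to the support of $\rho$ is at least $1/(2\Lambda)$. This gives (H2).

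For (H4) we follow the particle $q_c$ backward in time. Let $-2\le\Lambda\tau\le0$. In the variables $(q,y/\de)$, for $|q|\le2$ and bounded $y/\de$, the axial velocity is $O(1)$ and, by (\ref{V}), the transverse velocity is $\pa_\tau Y/\de+O(1)=O(\Lambda)$. The same bounds hold for their first derivatives. The time interval has length $2/\Lambda$, so the particle stays in such a region and the gradient of the flow in these variables is bounded. At earlier times Proposition \ref{fil} (i) applies. The flow is moderate down to time $t_0$, when the particle is within distance $\lesssim\de^6$ of $a_c$. Before $t_0$ the gradient of its flow is at most $2\Lambda$. The product of the three bounds is at most a power of $1/\e$, hence at most $\Lambda_+$.\qed

\begin{thm}\la{main}
Let $k>0$, $\beta\ge0$ and $T>0$. There exist $0\le\rho_0\in C_0^\infty(\Rr^3)$ and $F\in C_0^\infty(\Rr^3\times\Rr)$ such that the system (\ref{ob}, \ref{stokes}) with initial data $(\rho_0,\rho_0\II)$ has a solution which is $C^\infty$ on $\Rr^3\times[0,T)$ and is supported in a fixed ball. The velocity is bounded, the stress is nonnegative and bounded in $L^1(\Rr^3)$, and
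\be
\lim_{t\to T}\|\sigma(\cdot,t)\|_{L^p(\Rr^3)}=\infty\quad(1<p\le\infty),\qquad\int_0^T\|\na u(\cdot,t)\|_{L^\infty(\Rr^3)}dt=\infty .
\la{blow}
\ee
\end{thm}

\noindent{\bf Proof.} We take $k=T=1$. Let $u_*$ be a compactly supported, divergence-free Gevrey field of order two, equal to $(b_*(x_1),-\fr12\pa_1b_*(x_1)x')$ near the segment $[-1,1]$ of the axis. Let $\psi_*\ge0$ be a function of the same class, supported in $(0,1)$, with integral one. We start from
$$
u=\LL\psi_*(t)u_*(x),\qquad\rho=0,\qquad\sigma=0,\qquad p=0,\qquad F=-\Delta u,
$$
with $t_0=0$, the fixed frame, and $J(0)=[-\fr12,\fr12]$. Here $W_0=P^{-1/2}\II$, and $P(1)=1/\e$ at the origin. The computation in the proof of Proposition \ref{wag} gives $c\LL^{-2}\le P(t)/P(s)\le1/\e$. So this is a configuration of level $\e=\e_1$, if $\e_1$ is small. We take $\e_1\le\e(1)$.

Let $\e_{n+1}=(\e_n)_+$, and let $N_n$ be the largest $N\le n$ with $\e_n\le\e(N)$. Then $N_n\to\infty$ and $\sum1/\Lambda_n<\infty$. We apply Proposition \ref{step} repeatedly, with $N=N_n$ at step $n$. By (\ref{small}), the forces converge in $C^\infty(\Rr^3\times[0,1])$, the initial densities converge in $C^\infty(\Rr^3)$, and the velocities converge uniformly. The velocities and pressures are supported in a fixed ball that contains the polymer, and hence so are the forces. We extend the limit force smoothly in time, with compact support.

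On each interval $[0,t]$ with $t<1$ the velocities and pressures are independent of $n$ for large $n$. The equations (\ref{ob}) are linear for a given velocity, so the limit is a smooth solution on $[0,1)$. Its stress satisfies $\sigma\ge\sigma_{n+1}\ge0$ for every $n$, and $\sigma_{n+1}$ is continuous up to $t=1$. By (\ref{large}),
$$
\liminf_{t\to1}\|\sigma(\cdot,t)\|_{L^p}\ge\e_n^{\fr1{N_n}+\fr1p-1},
$$
and for $p>1$ the right hand side tends to infinity with $n$. The second claim in (\ref{blow}) follows from the first and (\ref{conf}). The $L^1$ bound follows from the energy balance
$$
\fr d{dt}\int\operatorname{Tr}\sigma\,dx+2\int|\na u|^2dx=2\int F\cdot u\,dx-\beta\int(\operatorname{Tr}\sigma-3\rho)\,dx .\qed
$$

\begin{rmk}
The solution is unique among smooth solutions with compactly supported stress and decaying velocity, by the $L^2$ estimate for differences. Because of its compact support it is also, after a dilation and a translation, a solution on the torus or in any domain with no-slip boundary conditions. It comes from a nonnegative solution of the kinetic equation, namely $\rho$ times the centered Gaussian in $m$ with covariance ${\mathsf C}$.
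\end{rmk}

\begin{rmk}
The density can be made positive almost everywhere. By Proposition \ref{step}, the supports of $u_{n+1}-u_n$ converge to one point $(x_\infty,T)$, and $u$ is smooth up to time $T$ away from it. The flow has a continuous, measure preserving limit at time $T$. So the labels that arrive at $x_\infty$ form a closed null set. A smooth density with compact support outside this set carries a stress that is smooth up to time $T$. We may add a rapidly convergent sum of such densities to $\rho_0$, and subtract $k$ times the divergence of their stress from $F$. The velocity does not change, $\rho_0$ and $F$ are now in the Schwartz class, and (\ref{blow}) still holds.
\end{rmk}

\end{document}
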